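\documentclass{article}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\A}{{\cal A}}
\newcommand{\pf}{\underline{Proof.} }
\newcommand{\df}{\par\vspace{.15cm}{\bf \underline{Definition.}} }

\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}

\newcounter{remarks}
\newcommand{\remark}{\par\vspace{.15cm}\refstepcounter{remarks}{\noindent \bf Remark \arabic{remarks}. }}

\begin{document}
\begin{center}
{\large A FREE SUBGROUP OF INFINITE INDEX CONTAINING\\ A POWER OF EVERY ELEMENT OF A HYPERBOLIC GROUP}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct a torsion-free hyperbolic group $G$ and a free subgroup $H$ of rank $2$ and infinite
index which contains a positive power of every element of $G$. This answers a question of Canary.
In addition, $H$ meets every conjugacy class, and the action of $G$ on the cosets of $H$ is
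faithful and highly transitive.
\end{abstract}

\section{\large Introduction}

Let $G$ be a hyperbolic group and let $H\le G$. We write $H^G$ for the union of the conjugates of $H$.
Following \cite{BO}, we call $H$ a {\it Burnside subgroup} if every element of $G$ has a positive
power in $H$.

A quasiconvex subgroup of infinite index is very far from being Burnside. Minasyan
\cite[Thms. 1, 2]{Min} proved that for such $H$ some infinite cyclic subgroup meets $H^G$ trivially, and
that $G$ is not a finite union of products of cosets of such subgroups. It is natural to ask how much of
this survives when quasiconvexity is replaced by an intrinsic finiteness condition on $H$. The basic case
is a question of Canary from Bestvina's list \cite[Section 1]{Bes}:

\vspace{.15cm}
{\it Must a finitely presented Burnside subgroup of a hyperbolic group have finite index?}

\vspace{.15cm}
The answer is positive for fundamental groups of closed hyperbolic $3$-manifolds (see \cite{Bes}). We show
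that in general it is negative, even for free subgroups.

\begin{thm}\label{t1}
There exist a torsion-free hyperbolic group $G$ and a free subgroup $H\le G$ of rank $2$ such that
$|G:H|=\infty$ and every element of $G$ has a positive power in $H$.
\end{thm}

An action on an infinite set is {\it highly transitive} if, for each $k$, it is transitive on
ordered $k$-tuples of distinct points.

\begin{thm}\label{t2}
In Theorem \ref{t1} one can arrange that $G$ has a finite $C'(1/6)$ presentation and that its action on the
right cosets of $H$ has the following properties:

(a) all cycles of every element are finite;

(b) every non-trivial element has a cycle of length $n$ for each $n\ge1$;

(c) the action is faithful and highly transitive.
\end{thm}

So both theorems of Minasyan quoted above fail, in the strongest possible way, for one and the same
two-generator free subgroup:

\begin{cor}\label{c1}
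For this pair, $G=H^G$, and $G=H\cup HgH$ for every $g\notin H$. The subgroup $H$ is maximal, it contains no
non-trivial normal subgroup of $G$, and its limit set is $\partial G$.
\end{cor}

Infinitely generated Burnside subgroups are obtained by closing up the orbits of elements one at a time
\cite{BO,Ch}; every step adds a generator. We build the coset graph of $H$ around the space-time diagram
of a Turing machine. The relators make this diagram grow from two loops without changing the fundamental
group. Each time an orbit is closed, the machine prints a description of a loop through the new edge, and
this attaches a ladder of $2$-cells which cancels the new generator. The orbits pass through the diagram of
the machine itself. The resulting self-reference is resolved by the recursion theorem.

The group is defined in section \ref{machine}. The coset graph is built in sections \ref{ext} and
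\ref{orbits}, and the theorems are proved in section \ref{proofs}. Earlier work and the origins of the ideas we use
are discussed in section \ref{known}.

\section{\large Some concepts and definitions}

Our graphs have directed edges labelled by letters of a finite alphabet $\A$; an edge traversed backwards
reads the inverse letter. The label and the length of a path $P$ are denoted by $lab(P)$ and $|P|$. A graph
is {\it folded} if for each $x\in\A^{\pm1}$ at most one edge labelled $x$ leaves each vertex. In a folded graph,
$p\cdot u$ denotes the end of the path labelled $u$ starting at $p$, if there is one.

\df A {\it slot} is a pair $(p,x)$, where $p$ is a vertex, $x\in\A^{\pm1}$, and $p\cdot x$ is undefined. A larger
graph {\it fills} the slot if $p\cdot x$ is defined there.

\vspace{.15cm}
We shall attach $2$-cells, called simply {\it cells}, along closed paths.

\df An {\it expansion} of a $2$-complex either adds a new vertex together with one edge joining it to an old
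vertex, or adds a new edge together with a cell whose boundary crosses this edge exactly once and otherwise
consists of old edges.

\vspace{.15cm}
A well-ordered sequence of expansions does not change the fundamental group.

\remark\label{cover} Let $G=\langle\A\mid R\rangle$, where no relator is a proper power. Let $Y$ be a
$2$-complex whose $1$-skeleton is connected, folded and has no slots, and whose cells are labelled by
relators. Suppose that every relator, read from any vertex, is the boundary of exactly one cell. Then $Y$ covers the
presentation complex. So $G$ acts transitively on the vertices of $Y$ by $p\mapsto p\cdot u$, and the stabilizer of
$p$ is isomorphic to $\pi_1(Y,p)$.

\section{\large Preliminaries}

Let $b\ge 10$. We call a finite set $R$ of cyclically reduced words {\it $b$-sparse} if $|r|\ge100b$ for all $r\in R$,
and each word of length $b$ occurs in at most one position in the cyclic words $r^{\pm1}$, $r\in R$.
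A {\it relator subword} is a subword of a cyclic permutation of some $r^{\pm1}$. If its length is at least
$b$, it determines $r$ and its own position in $r^{\pm1}$.

Fix such a set $R$ and put $G=\langle\A\mid R\rangle$. The presentation satisfies $C'(1/100)$, and no relator is a proper
power. The following facts are standard.

\begin{lemma}\label{sc} {\normalfont (\cite[Ch. V]{LS}, \cite{GH}, \cite{Ol})}
The group $G$ is torsion-free and hyperbolic. Every non-empty reduced word representing $1$ contains more than
$9/10$ of a cyclic permutation of some $r^{\pm1}$. The elements conjugating a non-trivial power of $g\ne1$ to a power of $g$
form a cyclic group. In particular, no positive power of $g$ is conjugate to a negative power of $g$.
\end{lemma}

\df A non-empty cyclically reduced word $w$ is {\it admissible} if every relator subword occurring in a power of
$w$ has length at most $|r|/2+b$, where $r$ is the corresponding relator.

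\vspace{.15cm}
Admissibility is decidable, and powers of admissible words are admissible. By Lemma \ref{sc}, admissible words
have infinite order in $G$.

\begin{lemma}\label{adm}
Every non-trivial element of $G$ is conjugate to an admissible word.
\end{lemma}

\pf Let $w$ be a shortest word in the conjugacy class. Suppose that a power of $w$ contains a relator subword $u$
with $|u|>|r|/2+b$. If $|w|>|r|/2$, then a cyclic permutation of $w$ contains more than half of $r^{\pm1}$ and can be
shortened. Otherwise $u$ has period $|w|<|u|-b$, so its first $b$ letters occur in two positions of $r^{\pm 1}$. Both cases are
impossible. $\square$

\vspace{.15cm}
Let $\varphi_0,\varphi_1,\dots$ be the standard enumeration of partial recursive functions.

\begin{lemma}\label{kleene} {\normalfont (Kleene's recursion theorem, \cite[\S11.2]{Rog})}
For every total recursive function $f$ there is $e$ with $\varphi_e=\varphi_{f(e)}$.
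\end{lemma}

\section{\large The Machine and the Group}\label{machine}

By a {\it machine} we mean a deterministic Turing machine $T$ with one tape, whose squares are numbered
$0,1,2,\dots$. It starts on a blank tape with the head in square $0$. We require that the head visits every square and returns to
square $0$ infinitely often. The tape has an {\it output track}, on which each square can receive, at most once, one of
the symbols $0,1,\#$.

Put $\theta(t)=1$ if the head is in square $0$ at time $t$, and $\theta(t)=0$ otherwise. This sequence has infinitely many $1$'s
and unbounded gaps between them, so it is {\it not eventually periodic}.

For $0\le i\le t$, the {\it state} $c(i,t)$ records the following data: the content of square $i$ at time $t$; the internal state
of $T$, if the head is in that square; whether $i=0$; whether $i=t$; and whether the square received its output at the last step.
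There are finitely many states, and $c(i,t+1)$ is a function of those among $c(i-1,t)$, $c(i,t)$, $c(i+1,t)$ which are
defined.

\vspace{.15cm}
{\bf The diagram.} Let $W$ be the folded graph with vertices $(i,t)$, $0\le i\le t$, where $t$ is called the {\it row}, and with the
following edges:

-- a horizontal edge $(i,t)\to(i+1,t)$ labelled $h$, for $i<t$;

-- a vertical edge $(i,t)\to(i,t+1)$ labelled $v_{\theta(t)}$;

-- a {\it state loop} at $(i,t)$ labelled $c(i,t)$;

-- if square $i$ receives the output $\mu$ at time $t_i$, a {\it message loop} labelled $\mu$ at each vertex $(i,t)$ with $i\le t\le t_i$.

\noindent Put $d_t=(t,t)$. The {\it staircase} is the path $d_0,(0,1),d_1,(1,2),d_2,\dots$.

The graph $W$ is generated from the loop at $d_0$ by finitely many {\it rules}. A rule has a {\it premise}, which is a labelled
tree with some loops attached, and it adds one edge. Each premise has a {\it base} vertex $p$ carrying a state loop. Below,
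$p\to p'$ and $q\to q'$ are vertical edges and $p\to q$ is a horizontal one. There is one rule for each choice of labels (for
combinations of states that cannot occur, the new state is chosen arbitrarily).

\vspace{.1cm}
(R1) If the state at $p$ says $i=0$, add the vertical edge from $p$ to a new vertex.

(R2) Given $p\to p'$ and $p\to q$, add a vertical edge with the label of $p\to p'$ from $q$ to a new vertex.

(R3) Given $p\to p'$, $p\to q$ and $q\to q'$, add a horizontal edge $p'\to q'$.

(R4) If the state at $p$ says $i=t$, given $p\to p'$, add a horizontal edge from $p'$ to a new vertex.

(R5) Given $p\to p'$, the horizontal edges at $p$, and the state loops at their other ends, add the state loop at $p'$.
(The state at $p$ tells which horizontal edges exist.)

(R6) If the state at $p$ says $i=t$, given $p\to p'$ and a horizontal edge leaving $p'$, add the state loop at the end of the latter.

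(R7) If the state at $p$ says that $\mu$ has just been received, add a $\mu$-loop at $p$.

(R8) Given $p\to p'$ and a $\mu$-loop at $p'$, add a $\mu$-loop at $p$.

\remark\label{rules} Wherever a premise occurs in $W$, the edge it adds is present. Every edge except the state loop at $d_0$ is added by
exactly one occurrence of one rule. The edges can be well-ordered so that each comes after those of its premise, and brings a
new vertex exactly when its rule says so. Indeed, take the grid edges and state loops row by row, and then the message loops, going down each column.

\vspace{.15cm}
For every label $x$ of the kinds above (a {\it machine letter}) introduce a {\it twin} $\bar x$. Let $\Gamma$ be obtained from $W$ by
adding to each edge a parallel edge with the twin label. Premises are doubled in the same way.

\vspace{.15cm}
{\bf The generators.} The alphabet $\A$ consists of the machine letters, their twins, two letters $a,\bar a$, and two sets
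$$K=\{\kappa_0,\dots,\kappa_9\},\qquad Z=\{z_0,\dots,z_9\}.$$
A {\it triple} is a reduced word $\rho x\sigma^{-1}$ with $\rho\in K\cup\{h^{-1}\}$, $x\in\A^{\pm1}$ and $\sigma\in K$.
Choose $L$ so large that the ordered pairs of triples can be given distinct {\it codes} $\#\mu_1\dots\mu_{L-1}$, $\mu_i\in\{0,1\}$.
A {\it block} is a code written on the output track in squares $j,\dots,j+L-1$. We say that it {\it starts} at $d_j$.

A {\it block premise} is a path labelled $\delta=v_{\epsilon_1}h\dots v_{\epsilon_L}h$, with the symbols of a code attached as loops at its vertices number
$0,2,\dots,2L-2$, and with a state loop saying $i=t$ at its initial vertex, which is the base. Thus each block gives an occurrence of
exactly one block premise along the staircase, and there are no other occurrences.

\vspace{.15cm}
{\bf The relators.} For a premise of either kind, let $y$ be the label of the state loop at the base. Let $\tau$ be the label of a depth-first tour of
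the doubled premise which starts at the base, goes out along the original edges, returns along their twins, and crosses each loop
of the premise other than the $y$-loop once. In $\Gamma$ twin edges are parallel, and state and message letters label only loops. So if
$\bar y\tau$ can be read from a vertex of $\Gamma$, then the premise occurs there.

Every relator has the form
\begin{equation}\label{rel}
r=\alpha\Bigl(\prod_{j=1}^{1000}\bar y\,y^{n_j}\,\bar y\,\tau\Bigr)\bar y .
\end{equation}
There are three families. In the first two, $y$ and $\tau$ come from the premise.

{\it Rule relators.} A rule adding an edge between vertices of its premise gives two relators, one for the new edge and one for its twin. The word $\alpha$ is read on
the closed path which goes from the base to that edge, crosses it, and returns to the base, using otherwise the original edges of the tree. A rule adding a new vertex
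gives one relator, in which the path goes out along the new edge and back along its twin.

{\it Ladder relators.} Each block premise gives two relators, with $\alpha=\rho x\sigma^{-1}\delta^{-1}$, one for each of the two triples
$\rho x\sigma^{-1}$ of its code.

{\it Link relators.} There is one for each reduced word $\alpha=z^{-1}xz'$ with $z,z'\in Z$ and $x\in\A^{\pm1}$. Here $y=a$ and $\tau$ is empty.

\vspace{.15cm}
Let $M$ exceed all the numbers $|\alpha|+|\tau|+3$, and also exceed $1000$ times the number of relators. Choose all exponents $n_j$, in all relators,
pairwise distinct in $[M,2M]$. Put $b=10M$, and let $\ell$ be the greatest length of a relator.

The words $\alpha,\tau$ are reduced and neither begin nor end with $y^{\pm1}$ or $\bar y^{\pm1}$, so the relators are cyclically reduced. Up to inversion, a relator subword of length $b$
contains a whole factor $\bar yy^{n_j}\bar y\tau$, and $\bar yy^{n_j}\bar y$ occurs nowhere else. Hence the set $R$ of relators is $b$-sparse.
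We put $G=G_T=\langle\A\mid R\rangle$.

Note that letters from $K$ occur only in the first three letters of ladder and link relators. No relator subword consists of four letters from $Z^{\pm1}$. Every letter is an admissible word.

A {\it relator path} is a path labelled by a relator subword. At each occurrence of the premise of a rule, its relators label closed paths in $\Gamma$. Attach
cells along them; these are the {\it rule cells}. From now on $\Gamma$ includes its rule cells.

\begin{lemma}\label{gamma}
(a) The complex $\Gamma$ is obtained by expansions from the vertex $d_0$ with its two state loops.

(b) Let $P$ be a relator path in $\Gamma$ with $|P|\ge b$. Then either $P$ lies on a rule cell, or $P$ belongs to a ladder relator of some block and passes
through the start of that block. In the second case $P$ lies on any cell labelled by this relator and based at that vertex.
\end{lemma}

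\pf (a) Follow the order in Remark \ref{rules}. A rule with two relators adds two edges, each together with its own cell. A rule with one relator adds
a pendant edge, and then its twin together with the cell.

(b) Up to reversing $P$, its label contains a factor $\bar yy^{n_j}\bar y\tau$. There are no $a$-edges in $\Gamma$, so the relator is not a link relator, and its
premise occurs at the vertex where this factor is read. The path $P$ and the cell pass through this vertex at the same position of $r$. Since the graph is folded, $P$ lies on
the cell. $\square$

\vspace{.15cm}
{\bf The choice of $T$.} Sections \ref{ext}--\ref{proofs} describe an algorithm $\Pi$ whose input is a machine $T$. It computes the presentation of $G_T$ and then builds finite
enlargements of $\Gamma$. It consists of finite computations and of searches for finite configurations, so it is a well-defined program for every input, although a search might
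never end. It deals with $\Gamma$ through two operations.

{\it Writing.} $\Pi$ prescribes a finite sequence of codes to consecutive squares. These squares must have numbers greater than those of all the squares written, and all the rows inspected, so far.

{\it Inspecting the rows up to $t$.} $\Pi$ simulates $t$ steps of $T$, which gives the grid edges and the state loops. It puts a $\mu$-loop at $(i,t')$, $t'\le t$, if it has already prescribed $\mu$ to
square $i$ and, in the simulation, this square received no output before time $t'$.

\begin{lemma}\label{fixed}
There is a machine $T$ whose output is exactly what $\Pi$ writes on input $T$. For this $T$, every inspection gives the true rows of $\Gamma$.
\end{lemma}

\pf From an index $e$ one can effectively build a machine $T_e$ which computes $\varphi_e(0),\varphi_e(1),\dots$ in turn and treats each value as an instruction to put a given symbol in a given
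square. It ignores illegal instructions, and it regularly interrupts this work for longer and longer excursions from square $0$. Let $f(e)$ be an index of the function which lists the
symbols written by $\Pi$ on input $T_e$, with their squares. The function $f$ is total recursive. Take $e$ from Lemma \ref{kleene} and put $T=T_e$.

Once the rows up to $t$ have been inspected, no square $i\le t$ is written any more. So the prescriptions known at the time of the inspection are all those that affect these rows. $\square$

\vspace{.15cm}
We fix this $T$, and with it $\Gamma$ and $G$. We have to describe $\Pi$ and to show that, on this input, all its searches end.

\section{\large Properties of Extensions}\label{ext}

\df An {\it extension} is a connected folded graph $Y$ obtained from $\Gamma$ by adding finitely many vertices and edges, together with the rule cells and finitely many further cells labelled by
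relators. The added edges are called {\it outer}. The {\it height} $ht(Y)$ is the highest row containing an endpoint of an outer edge ($ht(\Gamma)=0$). A block is {\it covered} in $Y$ if both its ladder
relators label cells based at its start.

\vspace{.15cm}
Every extension formed by $\Pi$ will cover all the blocks written before it was formed. After forming $Y$, and before writing anything else, $\Pi$ always inspects the rows up to $ht(Y)+\ell$. Consequently,
\begin{equation}\label{safe}
\mbox{every block starting at $d_j$ with $j\le ht(Y)+\ell$ is covered in $Y$.}
\end{equation}
We consider only such extensions.

\df A relator path in $Y$ is {\it open} if it has length at least $b$, contains an outer edge, and does not lie on a cell. We say that $Y$ is {\it tight} if all open paths have length less than $3b$, and
that $Y$ is {\it $k$-loose} if each open path has length at most $|r|/2+kb$, where $r$ is its relator.

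\begin{lemma}\label{old}
Let $Y\subseteq Y'$ be extensions, let $P$ be open in $Y'$, and let $Q$ be a subpath of $P$ which lies in $Y$. If $|Q|\ge b$, then $Q$ is open in $Y$.
\end{lemma}

\pf If $Q$ were on a cell of $Y'$, then $P$ would be on it too, because $lab(Q)$ determines its position in the relator and $Y'$ is folded. It remains to exclude $Q\subseteq\Gamma$. In that case the maximal subpath of $P$ in $\Gamma$ containing
$Q$ ends at an outer edge of $Y'$, so $Q$ lies in rows at most $ht(Y')+\ell$. By Lemma \ref{gamma}(b) and (\ref{safe}), $Q$ lies on a cell of $Y'$, which is impossible. $\square$

\df A {\it gap} consists of a path $P$, possibly trivial, and a non-empty word $u$ such that $lab(P)u$ is a cyclic permutation of some $r^{\pm1}$, and $P$ cannot be prolonged along this cyclic word in either direction.
The two slots which prevent the prolongation are the {\it ends} of the gap. A gap is identified with its reverse. A {\it link} is a gap of a link relator.

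\df An extension is {\it linked} if any two of its slots are joined by a finite chain of links. It is {\it good} if it is linked and each component of the subgraph formed by the $z_1$- and $z_2$-edges has a slot with
a letter in $\{z_1,z_2\}^{\pm1}$. A {\it stage} is a good tight extension which is obtained from $\Gamma$ by expansions.

\vspace{.15cm}
Call a vertex $p$ {\it roomy} if $(p,z)$ is a slot for some $z\in Z$.

\begin{lemma}\label{roomy}
If all vertices of a connected subgraph $N$ are roomy, then any two slots at vertices of $N$ are joined by a chain of links. In particular, $\Gamma$ is a stage.
\end{lemma}

\pf Let $(p,z)$ and $(p,x)$ be distinct slots, $z\in Z$. They are the ends of a link with trivial $P$, for a relator beginning with $z^{-1}xz'$. If $q=p\cdot x$, and $(p,z)$, $(q,z')$ are slots with $z,z'\in Z$, then
$z^{-1}xz'$ is reduced, and the edge from $p$ to $q$ is a link with these ends. $\square$

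\begin{lemma}\label{good}
Let $Y\subsetneq Y'$ be extensions, with $Y$ good and $Y'$ $12$-loose. Let $N\subseteq Y'$ be a connected subgraph with roomy vertices, containing all the new vertices. Assume that

(a) every link of $Y$ with exactly one end filled in $Y'$ has, after maximal prolongation in $Y'$, an end at a vertex of $N$;

(b) every new $z_1$- or $z_2$-edge has an endpoint of valence at most $3$.

\noindent Then $Y'$ is good.
\end{lemma}

\pf The prolongation in (a) does not lie on a cell, since one of its ends is still a slot. By looseness it is again a link. Let $s$ be a slot of $Y'$ at an old vertex. Join $s$ to a filled slot by a chain of links of $Y$, and stop at the first filled slot.
All links of this chain except the last remain links in $Y'$. By (a), $s$ is joined in $Y'$ to a slot at a vertex of $N$. Now Lemma \ref{roomy} shows that $Y'$ is linked. The condition on components follows from (b). $\square$

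\vspace{.15cm}
To {\it close} a finite family of gaps, attach for each gap $(P,u)$ an arc labelled $u$ from the end of $P$ to its beginning, attach a cell along $P$ and this arc, and fold the arcs with each other.

\begin{lemma}\label{closing}
Let $Y$ be a good $k$-loose extension, $k\le10$. Let $Y'$ be obtained by closing a finite family of gaps, each with $|P|\le|r|/2+10b$. Then:

(a) $Y'$ is obtained from $Y$ by expansions. A relator path which leaves $Y$ and does not lie on a new cell follows a single arc, for fewer than $b$ edges, and does not return to $Y$.

(b) $Y'$ is good and $(k+2)$-loose.

(c) If the family consists of all gaps whose path is open, then $Y'$ is tight.
\end{lemma}

\pf (a) Each arc has length at least $40b$. Consider the arcs with both orientations. Two of them which start at the same slot and have the same first $b$ letters come from the same oriented gap, by sparseness. So folding identifies only initial
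segments of length less than $b$. The result is a finite tree at each filled slot, the trees being joined by the disjoint middle parts of the arcs. In particular, $Y$ embeds in $Y'$. Delete one middle edge from each arc. What remains of the new part is
a forest, each tree of which is attached to $Y$ at one vertex. Each deleted edge can then be added together with its cell. This gives the expansions.

A reduced path leaving $Y$ moves outwards in one of the trees, and so follows one arc. If a relator path follows an arc for $b$ edges, it lies on the cell of that arc. This proves (a).

It follows that an open path of $Y'$ which meets $Y$ consists of a path $Q$ in $Y$ and fewer than $b$ new edges at each end. An open path which misses $Y$ can change arcs at most once, because between two changes it would cross a whole middle part. So its length is less than $2b$.
By Lemma \ref{old}, either $|Q|<b$ or $Q$ is open in $Y$. Hence $Y'$ is $(k+2)$-loose. In case (c) the family is finite, since each of its paths contains an outer edge. Every open path of $Y$ extends to the path of a gap, and so lies on a cell of $Y'$. Therefore $|Q|<b$, and $Y'$ is tight.

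To see that $Y'$ is good, add the arcs one at a time. All intermediate extensions are $12$-loose, by the above argument applied to subfamilies. The new vertices of each step span a connected graph $N$ and have valence at most $3$. A link with exactly one end filled is not part of the new cell, so its prolongation
stops in $N$ after fewer than $b$ edges. Apply Lemma \ref{good}. $\square$

\vspace{.15cm}
The operation in (c) will be called {\it tightening}. It turns a good $10$-loose extension, obtained from $\Gamma$ by expansions, into a stage.

\begin{lemma}\label{attach}
Let $Y$ be a stage and let $u$ be a subword of a power of an admissible word $w$. Let $Y_1$ be a folded graph obtained by attaching a path labelled $u$ to $Y$, either as a pendant path, or as an arc of length at least $3\ell$ between vertices $p$ and $q$.
In the second case assume that $d(p,q)\ge3b$ in $Y$ or that $w=z_0$. Then $Y_1$ is good and $5$-loose.
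\end{lemma}

\pf A relator path cannot cross the whole arc. So an open path either lies on the new path, or consists of a path $Q$ in $Y$ and one or two end portions on the new path. We have $|Q|<3b$ by Lemma \ref{old}, and each portion has length at most $|r|/2+b$.

Suppose there are two portions. If they start at the same slot, one of them is shorter than $b$, since otherwise some word of length $b$ would occur in both $r$ and $r^{-1}$. If they start at different slots, then $Q$ joins $p$ and $q$. Then $w=z_0$, and both portions have length at most $3$.
Hence $Y_1$ is $5$-loose. It is good by Lemma \ref{good}, with $N$ spanned by the new vertices. $\square$

\vspace{.15cm}
The next lemma is the only place where $\Pi$ writes. It cancels one superfluous generator of the fundamental group.

\begin{lemma}\label{ladder}
Let $Y$ be a good $7$-loose extension. Let $e$ be an outer edge, lying on no cell, such that $Y-e$ is obtained from $\Gamma$ by expansions. Suppose that $\omega_0$ is a closed path of outer edges such that

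(a) $\omega_0$ crosses $e$ exactly once and visits each vertex at most twice;

(b) each vertex of $\omega_0$ meets at most $5$ ends of outer edges;

(c) $\omega_0$ starts on the staircase, and no later vertex of the staircase meets an outer edge.

\noindent Then $\Pi$ can enlarge $Y$ to a stage, by adding edges labelled in $K$ and cells, and then tightening.
\end{lemma}

\pf Choose $m$ greater than $ht(Y)+\ell+1$ and greater than all rows inspected and all squares written so far. Put $p_0=(m-1,m)$. Let $\omega$ be the closed path which descends the staircase from $p_0$ to the start of $\omega_0$, follows $\omega_0$, and climbs back to $p_0$.
If its length is odd, insert the state loop at $d_{m-1}$ once. Write $lab(\omega)=x_1\dots x_{2k}$, and let $p_0,\dots,p_{2k}=p_0$ be the successive vertices. To find this label $\Pi$ inspects only rows below $m$.

Call $q_j=d_{m+jL}$, $0\le j\le k$, the {\it ports}. For $0<j<2k$ add an edge, called a {\it rung}, from $q_{\min(j,2k-j)}$ to $p_j$, with a label $\rho_j\in K$. At most $5$ labels are excluded by the outer edges at $p_j$, at most $2$ by the other visits of $\omega$ to $p_j$, and one by the other rung
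at the same port. So the labels can be chosen to keep the graph folded. Put $\rho_0=\rho_{2k}=h^{-1}$, which is the label of the edge from $q_0$ to $p_0$.

For $1\le j\le k$, the two words
$$\rho_{j-1}\,x_j\,\rho_j^{-1}\qquad\mbox{and}\qquad\rho_{2k-j+1}\,x_{2k-j+1}^{-1}\,\rho_{2k-j}^{-1}$$
label reduced paths from $q_{j-1}$ to $q_j$, so they are triples. Now $\Pi$ writes the codes of these $k$ pairs, beginning in square $m$. By Lemma \ref{fixed}, $\Gamma$ does contain these blocks, and the $j$-th one starts at $q_{j-1}$. Its two ladder relators label closed paths based at $q_{j-1}$. Attach cells along them, and call the resulting
extension $Y'$. It covers the new blocks.

There is one new cell for each step of $\omega$. Start from $Y-e$, and add these cells in order from both ends of $\omega$ towards $e$. Each of them comes with one new rung, except the last one, which comes with $e$. So $Y'$ is obtained from $\Gamma$ by expansions.

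Next we check that $Y'$ is $10$-loose. By Lemma \ref{old}, we need only consider an open path $P$ containing a rung. If its relator is a link relator, the rung reads the middle letter of $z^{-1}xz'$. There are no $Z$-edges at ports, so $P$ consists of the rung and a path in $Y$. Thus $|P|\le|r|/2+7b+1$.

Otherwise $r$ is a ladder relator. Then $P$ consists of at most three letters of the triple and at most two further subpaths. The latter contain no letters from $K$, and so lie in $Y$. If there is only one of them, then $|P|\le|r|/2+7b+3$. If there are two, then $P$ reads the whole triple, on a subpath which contains a port.
A port has no incoming $K$-edge and no outgoing $h$-edge, so it must be an endpoint of this subpath. One of the two further subpaths therefore has an endpoint at a port. Since $m>ht(Y)+\ell$, it lies in $\Gamma$, and by Lemma \ref{old} it is shorter than $b$. Hence $|P|\le|r|/2+8b+3$.

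Finally, let $N$ be the part of the staircase between $q_0$ and $q_k$. Its vertices meet no $Z$-edges. If a rung fills an end of a link, it does so as the middle letter of $z^{-1}xz'$, and the prolonged link has an end at the port of that rung. So $Y'$ is good by Lemma \ref{good}. It remains to tighten $Y'$. $\square$

\begin{lemma}\label{join}
Let $Y_1$ be obtained from a stage $Y$ by attaching an arc as in Lemma \ref{attach}. Then $\Pi$ can enlarge $Y_1$ to a stage, by closing a family of gaps, adding edges labelled in $K$ and cells, and tightening.
\end{lemma}

\pf Let $s,s'$ be the slots of $Y$ filled by the arc, and let $e$ be a middle edge of the arc. Since $Y$ is linked, $\Pi$ finds a chain of links of $Y$ from $s$ to $s'$ with no repeated slots. Let $\Sigma$ be a terminal part of the staircase, lying above $ht(Y_1)$ and above all slots of this chain that are located in $\Gamma$.
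Then $\Pi$ finds a shortest chain from a slot of the first chain to a slot $s_*$ at a vertex of $\Sigma$. The two chains form a tree $\cal T$, whose vertices are slots and whose edges are links. It has degrees at most $3$, and $s_*$ is its only slot on $\Sigma$ and is a leaf.

In $Y_1$, the links of $\cal T$ that end at $s$ or $s'$ are prolonged along the arc, without reaching $e$. The other links of $\cal T$ do not change. Close all these links. By Lemmas \ref{attach} and \ref{closing}, the result $Y_2$ is good and $7$-loose. The edge $e$ lies on no cell, and $Y_2-e$ is obtained from $Y$ by expansions.

Let $N$ be the subgraph of $Y_2-e$ spanned by the vertices not in $Y$. Arcs closing links with a common end share the edge which fills this end. The links that ended at $s$, or at $s'$, are closed by arcs ending on the corresponding half of the original arc. Since $\cal T$ is connected, $N$ is connected. It contains both endpoints of $e$, and it is joined
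to $\Sigma$ by the edge filling $s_*$. The bound on the degrees of $\cal T$ shows that the vertices of $N$ have valence at most $5$.

Let $\omega_0$ enter $N$ through $s_*$, follow a simple path in $N$ to $e$, cross $e$, and return to $s_*$ by a simple path in $N$. Lemma \ref{ladder} applies. $\square$

\section{\large Orbits of Elements}\label{orbits}

Let $w$ be a non-empty cyclically reduced word and let $p$ be a vertex of an extension. The {\it forward} and {\it backward $w$-rays} of $p$ are the maximal paths from $p$ reading initial segments of $www\dots$ and of $w^{-1}w^{-1}\dots$. We say that the {\it $w$-orbit of $p$ is closed} if $p\cdot w^n=p$ for some $n\ge1$.

\begin{lemma}\label{finite}
If the $w$-orbit of $p$ is not closed, then both rays are finite.
\end{lemma}

\pf Suppose, for instance, that the forward ray is infinite. The graph is folded, so the vertices $p\cdot w^n$ are distinct, and the ray crosses each edge only finitely many times. There are finitely many outer edges, so the ray eventually stays in $\Gamma$. From then on, each period changes the row by the same integer $d$.
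The rows are finite and bounded below, so $d>0$. For every large $t$ the ray crosses an edge between rows $t$ and $t+1$. One period later it crosses an edge with the same label between rows $t+d$ and $t+d+1$. Thus $\theta(t+d)=\theta(t)$ for all large $t$, which is false. $\square$

\begin{lemma}\label{power}
Let $p$ be a vertex of a stage $Y$, and let $w$ be admissible. Then $\Pi$ can enlarge $Y$ to a stage in which the $w$-orbit of $p$ is closed.
\end{lemma}

\pf By Lemma \ref{finite}, $\Pi$ can decide whether the orbit is already closed. Suppose it is not, and let $o$ be the end of the forward ray. For $n>\ell$, prolong this ray by a pendant path $P_n$ of length $n$, and tighten. By Lemma \ref{attach} this gives a stage $Y(n)$. If the orbit is not closed in $Y(n)$, let
$f_n$ and $g_n$ be the ends of the forward and backward rays there.

We claim that for some $n$ either the orbit is closed in $Y(n)$, or $d(f_n,g_n)\ge3b$. Granting this, $\Pi$ tries successive values of $n$ until it finds one. In the second case it attaches an arc of length at least $3\ell$ from $f_n$ to $g_n$, labelled so that the forward ray, the arc and the reversed backward ray
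together spell a power of $w$. Lemma \ref{join} then completes the proof.

Assume that the claim is false. Let $\Omega_n$ be the union of $P_n$ and the arcs of those closed gaps whose paths lie in $P_n$. With its cells, $\Omega_n$ is obtained from $P_n$ by expansions. So the label of every closed path in $\Omega_n$ is trivial in $G$. The path of any other closed gap contains an edge of $Y$, so
its ends lie in $Y$ or on the first $\ell$ edges of $P_n$. Hence $\Omega_n$ meets the rest of $Y(n)$ only within distance $2\ell$ of $o$. Here and below, distances are measured in $\Omega_n$.

At most one closed gap has an end at the tip of $P_n$, because such a gap is determined by the last $b$ edges of $P_n$. If the forward ray enters its arc, then the path of the gap and the part of the arc followed by the ray have total length at most $|r|/2+b$, since $w$ is admissible. So the ray stops on this arc. In any case, $f_n$
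lies in $\Omega_n$, within distance $\ell$ of the tip.

Since $w$ has infinite order, the distance from $o$ to the tip tends to infinity with $n$. So for large $n$ the vertex $g_n$ lies in $\Omega_n$, within distance $\ell+3b$ of the tip. Then a terminal part of the backward ray runs in $\Omega_n$ from a vertex within distance $2\ell$ of $o$ to $g_n$. Comparing its label with $lab(P_n)$, we get
$$w^{-j}=u_1w^iu_2\quad\mbox{in }G,$$
where $j\ge0$, the lengths of $u_1,u_2$ are bounded independently of $n$, and $i\to\infty$ as $n\to\infty$. It follows that $j\to\infty$ too. So there are two such equalities with the same $u_1,u_2$ and with exponents $i<i'$, $j<j'$. They give $w^{-(j'-j)}=u_1w^{i'-i}u_1^{-1}$, contrary to Lemma \ref{sc}. $\square$

\begin{lemma}\label{cycle}
Let $Y$ be a stage and let $w$ be admissible. Then $\Pi$ can enlarge $Y$ to a stage which contains an embedded cycle labelled $w$.
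\end{lemma}

\pf At a vertex of the staircase above $ht(Y)$, attach a pendant path labelled $z^4$, and at its tip attach a cycle labelled $w$. Choose $z\in Z$ so that the graph is folded. A relator path cannot cross the whole path $z^4$. So every open path has length less than $3b+6$ if it meets $Y$, and at most $|r|/2+b+6$ otherwise.
The extension is good by Lemma \ref{good}, with $N$ spanned by the new vertices. Apply Lemma \ref{ladder}, where $e$ is an edge of the cycle, and $\omega_0$ goes along $z^4$, around the cycle, and back. $\square$

\begin{lemma}\label{trans}
Let $(p_1,\dots,p_k)$ and $(q_1,\dots,q_k)$ be two tuples of distinct vertices of a stage $Y$. Then $\Pi$ can enlarge $Y$ to a stage in which $p_i\cdot u=q_i$ for all $i$, for some word $u$.
\end{lemma}

\pf From each vertex of $Y$, some positive word in $z_1,z_2$ cannot be read. Indeed, otherwise $z_1$ and $z_2$ would act injectively on the finite set of vertices reached by such words. They would then permute this set, and it would span a component with no slots for $z_1^{\pm1},z_2^{\pm1}$, although $Y$ is good. Only finitely many vertices
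meet $z_1$- or $z_2$-edges. Treating them in turn and concatenating, we find a positive word $w$ in $z_1,z_2$ which cannot be read anywhere in $Y$.

Attach pendant paths, one at a time, so that all $p_i'=p_i\cdot w$ and $q_i'=q_i\cdot w^{-1}$ become defined. Each relator path gains at most $3$ edges at each end in total. So the extension is $1$-loose, and it is good by Lemma \ref{good}. The $p_i'$ lie in new trees directed away from $Y$, and the $q_i'$ lie in new trees directed towards $Y$.
As the graph is folded, these are $2k$ distinct vertices. None of them meets a $z_0$-edge. Tighten this extension.

Call the component of a vertex in the subgraph of $z_0$-edges its {\it line}. Before the tightening, the lines of our $2k$ vertices were $2k$ distinct trivial paths. When a family of gaps is closed, a line which is a path grows by at most $3$ edges at each end. It does not close up or merge with another old line, because an arc contains
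no subword $z_0^{\pm4}$, and a reduced path leaving the old graph can only return after crossing a whole arc. Rungs do not affect the lines.

Put $n=3\ell+12k$. For $i=1,\dots,k$ in turn, attach an arc labelled by a power of $z_0$ from the end of the line of $p_i'$ to the beginning of the line of $q_i'$, so that $p_i'\cdot z_0^n=q_i'$, and apply Lemma \ref{join}. Each such step closes two families of gaps. So, before the $i$-th step, the lines not yet used are still distinct paths, and each has grown by at most
$3+6(i-1)\le6k$ edges at each end. Hence the required arc has length at least $3\ell$, and the step is possible. At the end, $u=wz_0^nw$ is the word we need. $\square$

\section{\large Proofs of Theorems \ref{t1}, \ref{t2}}\label{proofs}

\underline{Proof of Theorems \ref{t1} and \ref{t2}.} The algorithm $\Pi$ starts with the stage $Y_0=\Gamma$ and builds stages $Y_0\subseteq Y_1\subseteq\dots$. It uses Lemmas \ref{power}, \ref{cycle} and \ref{trans} in a dovetailed order, so that each of the following tasks is eventually carried out:

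-- for every vertex $p$ of any stage and every admissible word $w$, close the $w$-orbit of $p$;

-- for every admissible word $w$, create an embedded cycle labelled $w$;

-- for every two tuples of distinct vertices of any stage, of equal length, make some word take the first tuple to the second.

\noindent This completes the description of $\Pi$. By those lemmas, for the machine $T$ of Lemma \ref{fixed} each task takes finite time.

Let $Y_\infty=\bigcup Y_n$. Its $1$-skeleton is connected and folded. Every letter is admissible, so the first group of tasks fills all slots. Consider the path labelled by a relator $r$ from any vertex. It lies in some stage. If it contains an outer edge, then it lies on a cell, by tightness. If it lies in $\Gamma$, then $r$ is a rule relator, since the other
relators contain letters from $K$ or $Z$; so it lies on a cell by Lemma \ref{gamma}(b). Having length $|r|$, it is the boundary of that cell. No two cells have the same boundary, because each stage is built by expansions.

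By Remark \ref{cover}, $G$ acts transitively on the vertices of $Y_\infty$, and the stabilizer $H$ of $d_0$ is isomorphic to $\pi_1(Y_\infty,d_0)$. Each inclusion $\Gamma\subseteq Y_n$ induces an isomorphism of fundamental groups, and hence so does $\Gamma\subseteq Y_\infty$. By Lemma \ref{gamma}(a), $H$ is free of rank $2$; a basis consists of the letter $c(0,0)$ and its twin.
The graph $\Gamma$ is infinite, so $|G:H|=\infty$. The presentation satisfies $C'(1/6)$, and $G$ is torsion-free and hyperbolic by Lemma \ref{sc}.

Let $g\ne1$. By Lemma \ref{adm}, $g$ is conjugate to an admissible word $w$, which has the same cycle lengths as $g$. All cycles of $w$ are finite, by the first group of tasks. This proves (a). In particular, a positive power of $g$ fixes $d_0$, which proves Theorem \ref{t1}. The word $w^n$ is admissible, and an embedded cycle labelled $w^n$ gives a cycle of
$w$ of length exactly $n$. This proves (b), and the case $n=2$ shows that the action is faithful. High transitivity is given by the third group of tasks. $\square$

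\vspace{.15cm}
\underline{Proof of Corollary \ref{c1}.} By (b), every element fixes a coset, so $G=H^G$. The action is $2$-transitive, so there are exactly two double cosets and $H$ is maximal. It is faithful, so $H$ contains no non-trivial normal subgroup. The limit set of $H$ is closed and contains the attracting points of all non-trivial elements of $G$. These points are dense in $\partial G$. $\square$

\section{\large Known Results and Remarks}\label{known}

We now compare the theorems with the closest results known to us.

\vspace{.15cm}
{\bf Result 1:} a quasiconvex subgroup of infinite index has infinitely many double cosets \cite[Prop. 1]{Arzh}, and its conjugates miss some infinite cyclic subgroup \cite[Thm. 1]{Min}.

\vspace{.15cm}
By Corollary \ref{c1}, neither statement extends to finitely presented subgroups, or even to subgroups which are themselves hyperbolic.

\vspace{.15cm}
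{\bf Result 2:} Burnside subgroups of infinite index exist in non-cyclic free groups of finite rank \cite[Cor. 6]{BO} and in all non-elementary hyperbolic groups \cite[Thm. 3.8]{Ch}. Countable acylindrically hyperbolic groups without non-trivial finite normal subgroups have faithful highly transitive actions \cite{HO}.

\vspace{.15cm}
These constructions enlarge a subgroup infinitely many times, and they do not give finitely generated stabilizers. The general scheme of section \ref{proofs} comes from them. What is added here is Lemma \ref{ladder}, which keeps the stabilizer constant.

\vspace{.15cm}
{\bf Result 3:} there is an infinite finitely presented periodic group \cite{OAI}.

\vspace{.15cm}
Applied to this group, the construction of Rips \cite{Rips} gives a finitely generated normal Burnside subgroup of infinite index in a hyperbolic group. The ambient group has cohomological dimension $2$, so this subgroup is not finitely presented \cite{Bieri}, and Canary's question is not affected. Our proof does not use \cite{OAI}.

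\remark The relators (\ref{rel}) are padded in the manner of \cite{Rips}, and folded graphs are used as in \cite{St}. The idea of replacing a recursive list of generators by a finite one goes back to Higman \cite{Hig}. A diagram that computes its own description through the recursion theorem appears in the tilings of Durand, Romashchenko and Shen \cite{DRS}.
Aperiodic complexes were applied to a problem of Burnside type by Ivanov-Pogodaev and Kanel-Belov \cite{IK}.

\remark Finitely presented $C'(1/6)$ groups are virtually special \cite{Wise,Agol}. So Canary's question has a negative answer even for virtually special, and in particular for residually finite, hyperbolic groups.

\end{document}
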